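\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemme}[prop]{Lemma}
\numberwithin{equation}{section}
\def\A{{\mathbb A}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Fp{{\mathbb F}_p}
\def\s{\sigma}
\def\N{{\mathcal N}}
\def\HH{{\mathcal H}}
\def\cc{{\mathfrak c}}
\def\g{{\mathfrak g}}
\def\tG{\widetilde G}
\def\tM{\widetilde M}
\def\tr{{\rm tr}\,}
\def\vol{{\rm vol}}
\def\bs{\backslash}

\title[Solvable base change for semisimple groups]{Solvable base change for semisimple groups:\\ regular weights and $p$-adic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\small\tableofcontents}

\noindent{\bf Abstract.} Let $G$ be a semisimple group over a number field $F$, and $E/F$ a solvable Galois extension split at infinity. We prove two cases of Langlands' base change, for groups of every type and extensions of every degree. A cuspidal representation which is a discrete series of regular weight at one real place has a cuspidal base change to an inner form of $G_E$, with no hypothesis at the finite places. A stable supercuspidal packet at one split place may replace the real condition. If $G$ is compact at infinity, then for every prime $p$ base change defines a homomorphism of $p$-adically completed Hecke algebras. In particular, every algebraic modular eigenform modulo $p$ has a base change on $G_E$.

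\section{Introduction}

Langlands' base change conjecture predicts that an automorphic representation of a reductive group over a number field $F$ lifts to every finite extension $E$ of $F$. For $GL_n$ and cyclic extensions this is a theorem of Arthur and Clozel ([AC]). Badulescu and Henniart ([BH]) showed that the lift obeys the Shintani character relation at every place, on the whole discrete spectrum. For other groups a geometric conjugacy class contains several rational classes. The trace formulas then have endoscopic terms, which might cancel the term one wants to detect.

We remove these terms for two classes of automorphic forms. Over totally real fields the result reads as follows.

\medskip
\noindent{\bf Theorem.} {\it Let $G$ be a connected semisimple group over a totally real field $F$, and $E/F$ a totally real solvable Galois extension.

{\rm (a)} Let $\pi$ be a cuspidal representation of $G(\A_F)$ which is a discrete series of regular weight at one real place. Then $\pi$ has a cuspidal base change to an inner form of $G_E$ which is isomorphic to $G_E$ at all finite places.

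{\rm (b)} Assume that $G$ is compact at infinity, and let $p$ be any prime. Then every $p$-adic or mod $p$ system of Hecke eigenvalues of $G$ has a base change to $G_E$.}
\medskip

Base change is meant here at almost all places. The precise statements are {\bf Theorems B} and {\bf C} of section \ref{resglobal}. The first holds over any number field and has a variant at a finite place. In (b) nothing is assumed on the weight, the level, the residual eigenvalues or the splitting of $p$. It applies for instance to quadratic extensions and the compact forms of $G_2$, $F_4$, $E_7$ and $E_8$. For $G=PGSp_{2n}$ the inner form in (a) is $G_E$. So a cuspidal Siegel eigenform of any level, with trivial character and weight $k_1>\dots>k_n>n+1$, lifts to every such $E$, compatibly with its spin Satake parameters.

The closest earlier work is that of Labesse ([La2]), who obtained cyclic base change for general groups under Steinberg hypotheses at auxiliary finite places. For quasi-split symplectic and orthogonal groups one can pass through $GL_n$ by [Ar4], but this does not see spin parameters. Treumann and Venkatesh ([TV]) constructed base change modulo $p$ for cyclic extensions whose degree equals $p$.

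We now describe the proofs, which occupy section \ref{proofs}. We fix a place $v$ and add up the trace formulas of all the pure inner forms which are trivial outside $v$. If the local terms at $v$ depend only on the geometric conjugacy class, a count in Galois cohomology shows that the twisted and the ordinary sums are equal. Removing endoscopy by a function at one place is an idea of Kottwitz ([Ko4]), also used in [La2]. Our count covers real places and the non-elliptic terms, which is why one place is enough. We need neither the stabilization of the trace formula nor a weighted fundamental lemma.

This proves (a). For (b) we need suitable test functions at a place above $p$. {\bf Theorem A} provides them, as positive combinations of characters of small pro-$p$ subgroups. Their construction by Fourier transform follows Beuzart-Plessis ([BP]). Such characters are trivial modulo $p$, so the forms they select are $p$-adically dense. Congruence and density arguments of this kind are due to Emerton and Pa\v{s}k\=unas ([EP]) and to Fintzen and Shin ([FS]).

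We do not reach the full conjecture. We say nothing about everywhere unramified Maass forms, or about extensions which are not towers of cyclic ones. In (b) we do not prove that the lift of a classical form is classical.

\section{Notation and basic facts (local)}

Here $k$ is a local field of characteristic zero and $G$ a connected semisimple $k$-group. We let $K$ be a cyclic \'etale $k$-algebra of degree $l$, where $l$ is a prime or $1$, and $\s$ a generator of its Galois group.

\subsection{Pure inner forms and the norm map}\label{norm}
Up to the Fact below, $k$ may be any field of characteristic zero. An element of $G$ is {\bf strongly regular} if its centralizer is a maximal torus. Let $\cc$ be the variety of geometric conjugacy classes of such elements. For $a\in\cc(k)$, the centralizers of the elements of $a$ are canonically isomorphic, so they define a $k$-torus $T_a$.

Let $\xi$ be a $G$-torsor over $K$. Its automorphism group $G_\xi$ is a {\bf pure inner form} of $G_K$. We view it as a $k$-group by restriction of scalars. The $\s$-semilinear automorphisms of $\xi$ form a $k$-variety $\tG_\xi$, which is a component of a reductive group with neutral component $G_\xi$. For trivial $\xi$ we write $\tG$, so that $\tG(k)=G(K)\s$.

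We call $\delta\in\tG_\xi(k)$ strongly regular if $\delta^l$ is. The class of $\delta^l$ is then a point $\N\delta\in\cc(k)$, the {\bf norm} of $\delta$. Let $X_a(k)$ be the set of isomorphism classes of pairs $(\xi,\delta)$ with $\N\delta=a$. When $l=1$ we denote torsors by $z$ and write $Y_a(k)$ for $X_a(k)$. Thus $Y_a(k)$ is the set of conjugacy classes above $a$ in all the groups $G_z(k)$, $z\in H^1(k,G)$.

Over $\bar k$ we have $\tG=G^l\s$, and an element is determined up to conjugacy by the class of the product of its coordinates. So $\N^{-1}(a)$ is a homogeneous space with stabilizer $T_a$. Its quotient stack is a gerbe bound by $T_a$, whose $k$-points are the pairs $(\xi,\delta)$. This gives:

\medskip
\noindent{\bf Fact.} {\it The set $X_a(k)$ is non-empty if and only if the class of this gerbe in $H^2(k,T_a)$ is zero. In that case $H^1(k,T_a)$ acts simply transitively on it. The class and the action are compatible with extensions of $k$.}
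\medskip

Let $\Gamma_k$ be the absolute Galois group of the local field $k$. For a torus $T$ we have $H^1(k,T)=(X_*(T)_{\Gamma_k})_{\rm tors}$. Kottwitz defines a map $\alpha:H^1(k,G)\to\pi_1(G)_{\Gamma_k}$ ([Ko2], 1.2 and 1.4). Its kernel is the image of $H^1(k,G_{sc})$, which is trivial if $k$ is $p$-adic. It is additive under twisting. In particular, if $\alpha(y)$ denotes the invariant of the torsor underlying $y\in Y_a(k)$, then
\begin{equation}\label{alpha}
\alpha(t\cdot y)=\alpha(y)+\bar t\qquad(t\in H^1(k,T_a)),
\end{equation}
where $\bar t$ is the image of $t$ in $\pi_1(G)_{\Gamma_k}$.

\subsection{Matching functions}\label{matching}
Test functions are smooth and compactly supported, and finite under a maximal compact subgroup if $k$ is Archimedean. Each comes with a Haar measure on the group. We fix one Haar measure on each $T_a(k)$ and use it for all the orbital integrals $O_\delta(\phi)$ with $\N\delta=a$. For $\phi$ on $\tG(k)$, let $SO_a(\phi)$ be the sum of the $O_\delta(\phi)$ over the classes of norm $a$ in $\tG(k)$. Define $SO_a(f)$ in the same way for $f$ on $G(k)$. We say that $\phi$ and $f$ {\bf match} if $SO_a(\phi)=SO_a(f)$ for all $a$.

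\smallskip
(M1) Let $K=k^l$. Taking the first coordinate of $\delta^l$ identifies $X_a(k)$ with $Y_a(k)$. A function $\phi$ and its direct image $f$ under this map have the same orbital integrals. Every convolution $f_1*\dots*f_l$ is such a direct image. The $\s$-stable irreducible representations are the $\rho^{\otimes l}$. If $\s$ acts by cyclic permutation, the twisted character of $\rho^{\otimes l}$ is $\chi_\rho(\delta^l)$, and its trace on $\phi$ is $\tr\rho(f)$.

(M2) Let $G$ and $K/k$ be unramified, and let $b$ be the base change homomorphism from the spherical Hecke algebra of $G(K)$ to that of $G(k)$. Then $\phi\s$ and $b(\phi)$ match. For $K$ a field this is the fundamental lemma of [Ko3], [Cl1] and [La1]. For $K=k^l$ it is (M1). The modulus characters correspond under the norm, so $b$ is defined over $\Z[1/q]$, where $q$ is the cardinality of the residue field.

(M3) Let $G$ be split and $k$ be $p$-adic. Let $I$ be an Iwahori subgroup, of volume $1$, and $Q$ the characteristic function of $I\lambda(\varpi)I$, with $\lambda$ strictly dominant. Then $Q$ is invertible in the Iwahori Hecke algebra. For $r\geq1$ the support of $Q^r$ is $I\lambda(\varpi)^rI$, which consists of strongly regular elements.

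\subsection{Pseudo-coefficients and packets}\label{packets}
A test function is {\bf cuspidal} if its orbital integrals vanish whenever $T_a$ is isotropic. Let $\tilde\rho$ be an irreducible square integrable representation of $G_\xi(k)$, extended unitarily to $\tG_\xi(k)$. Let $\delta$ have norm $a$, let $A$ be the maximal split subtorus of $T_a$, and let $\tM$ be its centralizer in $\tG_\xi$. By [Ar2], Theorem 5.1, and its twisted version [Wa2], 7.1, $\tilde\rho$ has a cuspidal pseudo-coefficient $\phi_{\tilde\rho}$ whose invariant weighted orbital integrals are
\begin{equation}\label{pseudo}
I_{\tM}(\delta,\phi_{\tilde\rho})=(-1)^{\dim A}\,|D(\delta)|^{1/2}\,\vol(T_a(k)/A(k))^{-1}\,\overline{\chi_{\tilde\rho}(\delta)}.
\end{equation}
Here $D$ is the Weyl discriminant. The measure on $A(k)$ is the one attached to the measure on $X_*(A)\otimes\R$ which defines the weights.

For $l=1$ we write $f_\rho$ for this function. The case $A=1$ of (\ref{pseudo}) and Weyl's integration formula show that $\tr\rho'(f_\rho)$ is the elliptic scalar product of $\chi_{\rho'}$ and $\chi_\rho$. By (M1), so is the trace of $\rho'^{\otimes l}$ on $\phi_{\rho^{\otimes l}}$. Let $e(G_z)$ be the Kottwitz sign ([Ko1]).

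\medskip
\noindent{\bf Definition.} Let $P$ be a finite set of pairs $(z,\rho)$, with $z\in H^1(k,G)$ and $\rho$ an irreducible square integrable representation of $G_z(k)$. We call $P$ a {\bf packet} if there are real numbers $m_\rho>0$ such that
$$(z,\gamma)\longmapsto e(G_z)\sum_{(z,\rho)\in P}m_\rho\chi_\rho(\gamma)$$
is constant on each $Y_a(k)$. The packet is {\bf isolated} if $\tr\rho'(f_\rho)=0$ whenever $(z,\rho)\in P$ and $\rho'\not\simeq\rho$ is irreducible and unitary.

\medskip
\noindent{\bf Examples.} (1) Let $k=\R$, and assume that $G(\R)$ has a discrete series. A discrete series has {\bf regular weight} if it has the infinitesimal character of an algebraic representation with strictly dominant highest weight $\mu$. The discrete series of the groups $G_z(\R)$ with this infinitesimal character form a packet, with $m_\rho=1$ ([Sh]).

This packet is isolated. Indeed, if $\tr\rho'(f_\rho)\neq0$, then $\rho'$ has the same infinitesimal character as $\rho$. If $\rho'$ is unitary, its restriction to the neutral component is a sum of modules $A_{\mathfrak q}(\mu)$, by [SR]. As $\mu$ is regular, $\mathfrak q$ is a Borel subalgebra. So $\rho'$ is square integrable, and $\rho'\simeq\rho$ by orthogonality.

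(2) Every packet made of supercuspidal representations is isolated. For tame groups and large $p$, the regular supercuspidal $L$-packets are packets in our sense ([FKS]).

(3) A product of isolated packets is an isolated packet of the product group.

\subsection{Fourier transforms}\label{fourier}
Let $k$ be $p$-adic. We define the Fourier transform on the Lie algebra $\g_z(k)$ by a character $\psi$ of $k$ and the Killing form $B$. We use the self-dual measure on $\g_z(k)$ and the corresponding measure on $G_z(k)$. Let $\varepsilon(z)$ be the quotient of the Weil indices of $\psi\circ B$ on $\g_z(k)$ and on $\g(k)$.

For a regular semisimple geometric class $s$ defined over $k$, let $SO^z_s$ be the sum of the orbital integrals over the rational orbits in $s\cap\g_z(k)$. We shall use Waldspurger's theorem ([Wa1], identity 1.2, in the case of inner forms):

\medskip
\noindent(W) {\it On the regular semisimple set, $\varepsilon(z)\widehat{SO^z_s}$ is a function whose value at $Y$ depends only on $s$ and the geometric class of $Y$, and not on $z$.}

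\section{Results (local)}

In this section $k$ is $p$-adic. Given a family $f=(f_z)$ of test functions on the groups $G_z(k)$, and $y=(z,\gamma)\in Y_a(k)$, we put $O_y(f)=O_\gamma(f_z)$. We use the same notation for families $\phi=(\phi_\xi)$.

\medskip
\noindent{\bf Theorem A.} {\it For every large integer $n$ there are families $f^n=(f_z^n)$ and $\phi^n=(\phi^n_\xi)$, and a function $\theta_n$ on $\cc(k)$, with the following properties.

{\rm (a)} For each $z$, the function $\varepsilon(z)^{-1}f_z^n$ is a non-zero combination, with positive coefficients, of smooth characters of a torsion-free open pro-$p$ subgroup $U_{z,n}$, extended by zero. The groups $U_{z,n}$ form a basis of neighbourhoods of $1$.

{\rm (b)} We have $O_y(f^n)=\theta_n(a)$ for all $y\in Y_a(k)$, and $O_x(\phi^n)=\theta_n(a)$ for all $x\in X_a(k)$.

{\rm (c)} If $\theta_n(a)\neq0$, then $T_a$ is anisotropic and the sets $X_a(k)$ and $Y_a(k)$ are non-empty.}
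\medskip

There is no restriction on $p$, and both $G$ and $K/k$ may be wildly ramified.

\section{Notation and basic facts (global)}\label{notglobal}

Let $G$ be a connected semisimple group over a number field $F$, with ad\`ele ring $\A$ and absolute Galois group $\Gamma$. Let $E/F$ be a finite extension. A representation $\Pi$ of an inner form of $G_E$ is a {\bf base change} of $\pi$ if, for almost all places $u$ of $F$ and all $w|u$, the unramified parameter of $\Pi_w$ is the restriction of that of $\pi_u$. Let $\HH_F^S$ and $\HH_E^S$ be the spherical Hecke algebras outside a large finite set $S$ of places of $F$. In terms of their characters, the condition reads $c_\Pi=c_\pi\circ b$.

\subsection{The forms attached to a place}
Fix a place $v$ of $F$, with decomposition group $\Gamma_v$. Let $E/F$ be cyclic of degree $l$, a prime or $1$. Let $\Xi\subset H^1(E,G)$ be the finite set of classes which are trivial at all places not above $v$. For $\xi\in\Xi$ we fix trivializations at those places, almost all of them integral. They identify $G_\xi(\A^v)$ and $\tG_\xi(\A^v)$ with the same objects for the trivial torsor.

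For $l=1$ we write $Z$ in place of $\Xi$. If $z\in Z$, the product formulas of Weil and Kottwitz ([Ko1], and [Ko2], \S2) give
\begin{equation}\label{product}
\varepsilon(z_v)=1,\qquad e(G_{z_v})=e(G_{F_v}),\qquad \alpha(z_v)\in\Lambda,
\end{equation}
where $\Lambda$ is the kernel of $\pi_1(G)_{\Gamma_v}\to\pi_1(G)_\Gamma$. For a torus $T$ over $F$, Tate--Nakayama duality gives the exact sequence
\begin{multline}\label{TN}
H^1(F,T)\to\bigoplus_uH^1(F_u,T)\to(X_*(T)_\Gamma)_{\rm tors}\\
\to H^2(F,T)\to\bigoplus_uH^2(F_u,T).
\end{multline}

If $\xi$ is trivial at every place, then $G_\xi\simeq G_E$, by the Hasse principle for adjoint groups ([PR], Theorem 6.22). This isomorphism differs from our local identifications by an ad\`elic point of the adjoint group. So it does not change the Hecke operators at almost all places.

\subsection{The trace formula}\label{TF}
If $\tG_\xi(F)$ is non-empty, then $\tG_\xi(\A)$ acts on $L^2(G_\xi(F)\bs G_\xi(\A))$. A test function $\phi$ acts on the cuspidal subspace by a trace class operator, whose trace we denote by $J_\xi(\phi)$. If $\tG_\xi(F)$ is empty we put $J_\xi=0$.

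For non-compact quotients we use the invariant trace formula of [Ar1]. Its hypotheses in the twisted case are established in [KR] and [DM]. When $\phi_v$ is cuspidal it has the following properties ([Ar1], I, \S\S8--9 and II, Theorem 7.1; compare [Ar3], \S3).

\smallskip
(T1) The spectral side reduces to its discrete part. This consists of the trace on the discrete spectrum, and of twisted traces of constituents of representations unitarily induced from proper parabolic subgroups.

(T2) Each geometric term $I_{\tM}(\delta,\phi)$ is the product of $I_{\tM}(\delta,\phi_v)$ and an invariant integral of $\phi^v$ over classes with the same semisimple part as $\delta$.

(T3) Each strongly regular rational class, of norm $a$, occurs once on the geometric side, with coefficient $\vol(T_a(F)\bs T_a(\A)^1)$. The corresponding $\tM$ is the centralizer of the maximal $F$-split subtorus $A$ of $T_a$. We have $I_{\tM}(\delta,\phi_v)=0$ unless $A$ is also the maximal $F_v$-split subtorus.

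\subsection{Completed Hecke algebras}
We call $G$ {\bf definite} if $F$ is totally real and $G(F\otimes\R)$ is compact. Let $G$ be definite, $p$ a prime, and $U^p$ a compact open subgroup of $G(\A_f^p)$. Let $\mathcal C$ be the module of continuous functions
$$G(F)\bs G(\A_f)/U^p\longrightarrow\Z_p.$$
Let $S$ contain the places above $p$ and those where $U^p$ is not hyperspecial. The {\bf completed Hecke algebra} $\T^S(G,U^p)$ is the closure of the image of $\HH_F^S$, taken with coefficients in $\Z_p$, in $\prod_W{\rm End}(\mathcal C^W)$. Here $W$ runs over the compact open subgroups of $G(F\otimes\Q_p)$. This algebra is a compact ring and acts faithfully on $\mathcal C$.

Its continuous characters with values in $\overline\Q_p$ or $\overline{\mathbb F}_p$ are the $p$-adic or mod $p$ {\bf systems of Hecke eigenvalues}. We fix an isomorphism $\C\simeq\overline\Q_p$. Every automorphic representation of $G$, of any weight, then defines such a system for small enough $U^p$ ([Gr], [Em]).

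\section{Results (global)}\label{resglobal}

Let $E/F$ be a tower of cyclic extensions, for instance a solvable Galois extension. We assume that every Archimedean place of $F$ splits completely in $E$.

\medskip
\noindent{\bf Theorem B.} {\it Let $v$ be a place of $F$ which splits completely in $E$, and $P$ an isolated packet of $G_{F_v}$. Let $\pi$ be a cuspidal representation of $G(\A)$ with $\pi_v\in P$. Then there are a class $\xi\in H^1(E,G)$ and a cuspidal representation $\Pi$ of $G_\xi$ such that:

{\rm (a)} $\Pi$ is a base change of $\pi$;

{\rm (b)} $\Pi_w\in P$ for $w|v$, and $\Pi_w\simeq\pi_u$ if $w$ divides an Archimedean place $u\neq v$;

{\rm (c)} $\xi_w$ is trivial for $w\nmid v$, and comes from $H^1(E_w,G_{sc})$ for $w|v$.

In particular $G_\xi\simeq G_E$ if $v$ is finite, or if $H^1(F_v,G_{sc})$ is trivial.}

\medskip
\noindent{\bf Theorem C.} {\it Let $G$ be definite, $p$ any prime and $U^p$ any level. There are a finite set $S$ and a level $V^p$ for $G_E$ such that $b:\HH_E^S\to\HH_F^S$ induces a continuous homomorphism
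$$\T^S(G_E,V^p)\longrightarrow\T^S(G,U^p).$$}

The Theorem of the introduction follows from these two results and Example (1) of section \ref{packets}.

\medskip
\noindent{\bf Remark.} A mod $p$ system factors through the Hecke algebra of some $\mathcal C^W$, so it has an eigenvector in $\mathcal C^W\otimes\overline{\mathbb F}_p$. Thus the base change of a mod $p$ eigenform is again a mod $p$ eigenform of finite level.

\section{Proofs}\label{proofs}

In sections \ref{descent} and \ref{proofA} the field $k$ is $p$-adic.

\subsection{Transfer near the identity}\label{descent}
We use a form of Harish-Chandra descent. Fix a faithful representation of $G$ and a small $\eta>0$. Let $\Omega_z\subset G_z(k)$ and $\omega\subset\cc(k)$ be defined by the condition that all eigenvalues lie within $\eta$ of $1$. On $\Omega_z$, the maps $\log$ and $\gamma\mapsto\gamma^{1/l}=\exp(l^{-1}\log\gamma)$ are open analytic embeddings which commute with geometric conjugation. For $a\in\omega$, define
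$$j:Y_a(k)\to X_a(k),\qquad (z,\gamma)\mapsto(z_K,\gamma^{1/l}\s).$$
On the geometric class $a$, the map $\gamma\mapsto\gamma^{1/l}\s$ is an equivariant $k$-morphism. It induces a morphism of gerbes which is the identity on $T_a$. Hence $j$ is bijective.

\begin{lemme}\label{near}
Let $f$ be a test function supported in $\Omega_z$. There is a test function $j_*f$ on $\tG_{z_K}(k)$ whose orbital integral is $O_\gamma(f)$ on each class $j(z,\gamma)$, and zero on the other strongly regular classes. In particular, for trivial $z$, the functions $j_*f$ and $f$ match.
\end{lemme}

\noindent{\bf Proof.} Consider the map $(g,\gamma)\mapsto g^{-1}\gamma^{1/l}\s g$ on $G_z(K)\times\Omega_z$. On $\g_z(K)/\g_z(k)$, the eigenvalues of ${\rm Ad}(\gamma^{1/l}\s)$ are close to non-trivial $l$-th roots of unity, hence different from $1$. So the map is a submersion.

Suppose that $g^{-1}\gamma^{1/l}\s g=\gamma'^{1/l}\s$. Taking $l$-th powers gives $g^{-1}\gamma g=\gamma'$. Then $g$ also conjugates $\gamma^{1/l}$ to $\gamma'^{1/l}$, so it commutes with $\s$. The fibers of the map are therefore the orbits of $G_z(k)$.

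Choose a test function $\beta$ on $G_z(K)$ of integral $1$. Put
$$j_*f(g^{-1}\gamma^{1/l}\s g)=\int_{G_z(k)}\beta(hg)f(h\gamma h^{-1})\,dh,$$
and extend by zero. This is a test function, and Fubini's theorem gives its orbital integrals. \qed

\subsection{Construction of the test functions (Theorem A)}\label{proofA}
The group $G$ has an anisotropic maximal torus, and such a torus transfers to every $G_z$ ([Ko2], \S10). So there is a non-empty compact open set $\omega_0$ of elliptic regular geometric classes in the Lie algebra, each of which meets every $\g_z(k)$. Let $V_z\subset\g_z(k)$ be its inverse image. For a test function $h$ and an elliptic regular $Y$, put
$$\bar h(Y)=\int_{G_z(k)}h({\rm Ad}(g)Y)\,dg.$$

The group $G_z(k)$ acts properly on $V_z$ with compact quotient. Choose $h_0\geq0$ supported in $V_z$ with $\bar h_0>0$ on $V_z$, and put $h_z=h_0/\bar h_0$. Then $\bar h_z$ is the characteristic function of $V_z$. Let $H_z$ be the Fourier transform of $h_z$.

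The function $h_z$ vanishes on every proper parabolic subalgebra. So the integral of $H_z$ over any coset of the nilradical of such a subalgebra is zero. Hence the non-elliptic regular orbital integrals of $H_z$ vanish.

Now let $h'$ be supported in the elliptic regular set. Apply Parseval's formula to $H_z\circ{\rm Ad}(g)$ and $h'$, and integrate over $g$. By properness both double integrals are over compact sets. We get
$$\int\bar H_z\,h'=\int\bar h_z\,\widehat{h'}=\int_{\omega_0}SO^z_s(\widehat{h'})\,ds.$$
The second equality is Weyl's integration formula, in which the measure $ds$ does not depend on $z$. By (W), $\varepsilon(z)\bar H_z(Y)$ depends only on the geometric class of $Y$. So all the regular orbital integrals of the family $(\varepsilon(z)H_z)$ depend only on the geometric class.

Choose a lattice $L_z\subset\g_z(k)$ such that $h_z$ is invariant under the dual lattice. As $h_z\geq0$, the function $H_z$ is a positive combination of finitely many characters $\psi(B(X_i,\cdot))$ of $L_z$, extended by zero. For large $n$ put $U_{z,n}=\exp(p^nL_z)\subset\Omega_z$ and
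$$f_z^n(\exp(p^nY))=\varepsilon(z)H_z(Y)\qquad(Y\in L_z),$$
with $f^n_z=0$ outside $U_{z,n}$. For large $n$, the Campbell--Hausdorff formula shows that $U_{z,n}$ is a torsion-free pro-$p$ group. It also shows that
$$p^{-n}\log\big(\exp(p^nY)\exp(p^nY')\big)-Y-Y'$$
tends to $0$ uniformly on $L_z\times L_z$. So each $\psi(B(X_i,p^{-n}\log(\cdot)))$ is a character of $U_{z,n}$ for large $n$. This proves (a).

Since $\log$ commutes with geometric conjugation, $O_y(f^n)$ is constant on $Y_a(k)$. Call its value $\theta_n(a)$, and put $\theta_n(a)=0$ if $Y_a(k)$ is empty. It vanishes unless $a\in\omega$ and $T_a$ is anisotropic. Finally let $\phi^n_\xi$ be the sum of the $j_*f^n_z$ over the $z$ with $z_K\simeq\xi$. Claims (b) and (c) follow from Lemma \ref{near} and the bijectivity of $j$. \qed

\subsection{Counting rational classes}
From now on the setting is global. Until section \ref{proofB}, $E/F$ is cyclic of degree $l$, a prime or $1$, and split at infinity. We call $a\in\cc(F)$ {\bf admissible} if $T_a$ has the same split rank over $F$ and over $F_v$. Let $B_a$ be the kernel of $H^1(F,T_a)\to\bigoplus_{u\neq v}H^1(F_u,T_a)$. It is a finite group.

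\begin{prop}\label{count}
Let $a$ be admissible, with $X_a(F_v)$ non-empty. Let $\delta\in\tG(\A^v)$ have norm $a$.

{\rm (a)} Exactly $|B_a|$ elements of $X_a(F)$ localize to the class of $\delta_u$ at every $u\neq v$.

{\rm (b)} If $l=1$, the invariants $\alpha(z_v)$ of these elements are equally distributed in $\Lambda$.
\end{prop}

\noindent{\bf Proof.} Put $L=X_*(T_a)$. The map $L_{\Gamma_v}\to L_\Gamma$ is a surjection between finitely generated groups of the same rank. So its kernel is finite, and it is surjective on torsion subgroups. By (\ref{TN}) it follows that
\begin{itemize}
\item[(i)] $H^2(F,T_a)\to\bigoplus_uH^2(F_u,T_a)$ is injective;
\item[(ii)] $H^1(F,T_a)\to\bigoplus_{u\neq v}H^1(F_u,T_a)$ is surjective.
\end{itemize}

(a) All the sets $X_a(F_u)$ are non-empty. By (i) and the Fact of section \ref{norm}, there is some $x\in X_a(F)$. For $u\neq v$, the classes $x_u$ and $\delta_u$ differ by an element $t_u\in H^1(F_u,T_a)$. For almost all $u$, both are integral points of a gerbe bound by a torus over the ring of integers of $F_u$, and then $t_u=0$ by Lang's theorem. By (ii) we can modify $x$ so that all the $t_u$ vanish. The solutions then form a principal homogeneous space under $B_a$.

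(b) The invariants lie in $\Lambda$ by (\ref{product}). In view of (\ref{alpha}), it is enough to show that $B_a$ maps onto $\Lambda$. By (\ref{TN}), $B_a$ maps onto the finite group $\ker(L_{\Gamma_v}\to L_\Gamma)$. This kernel and $\Lambda$ are both generated by the elements $gm-m$, with $g\in\Gamma$ and $m$ in $L$ or $\pi_1(G)$ respectively. As $L\to\pi_1(G)$ is surjective, the claim follows. \qed

\subsection{The trace formula comparison}
We work in one of two situations. In each of them we have families $(f_z)$ and $(\phi_\xi)$ at $v$, and a function $\theta$ on $\cc(F_v)$.

\smallskip
{\bf (I)} The group $G$ is definite and $v$ is finite. We take $f^n$, $\phi^n$ and $\theta_n$ from Theorem A.

{\bf (II)} The place $v$ splits in $E$, and $P$ is an isolated packet at $v$. We take
$$f_z=e(G_{F_v})\,e(G_z)\sum_{(z,\rho)\in P}m_\rho f_\rho.$$
Only the torsors $\xi=(z,\dots,z)$ have $\tG_\xi(F_v)$ non-empty. For these, $\phi_\xi$ is the same combination of the $\phi_{\rho^{\otimes l}}$. We let $\theta(a)$ be the constant value on $Y_a(F_v)=X_a(F_v)$ of the same combination of the $\overline{\chi_\rho}$, or $0$ if this set is empty.
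\smallskip

For global $z$ and $\xi$, we write $f_z$ and $\phi_\xi$ for the functions attached to $z_v$ and $\xi_v$. In both situations (\ref{product}) gives
\begin{equation}\label{positive}
\tr\rho(f_z)\geq0\quad\text{for all $z\in Z$ and all irreducible unitary $\rho$.}
\end{equation}

\begin{lemme}\label{geom}
Let $\phi^v=\otimes_{u\neq v}\phi_u$ have strongly regular support at one finite place. Then for every $\xi\in\Xi$,
$$J_\xi(\phi_\xi\phi^v)=\sum_\delta w(a)\,\theta(a)\,O_\delta(\phi^v).$$
The sum is over the strongly regular classes of $\tG_\xi(F)$ whose norm $a$ is admissible. The number $w(a)$ does not depend on $\xi$ or on $l$.
\end{lemme}

\noindent{\bf Proof.} In situation (I) the quotient is compact, since $\xi$ is trivial at infinity. The formula is then the usual trace formula together with Theorem A, with $w(a)=\vol(T_a(F)\bs T_a(\A))$.

In situation (II) we apply section \ref{TF}. A unitary representation with non-zero twisted trace on $\phi_\xi$ is square integrable, because $P$ is isolated. Such a representation is not a constituent of one unitarily induced from a proper parabolic subgroup. Indeed it would be a subrepresentation, and Frobenius reciprocity would give it a unitary central exponent, contrary to Casselman's criterion. Moreover a discrete automorphic representation with a tempered component is cuspidal ([Wl], and [Cl2], 4.10). So by (T1) the spectral side is $J_\xi(\phi_\xi\phi^v)$.

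By (T2) and the support condition, only strongly regular classes contribute to the geometric side. By (T3) their norms are admissible. We insert (\ref{pseudo}) and use the product formula for $D(\delta)$. This gives the lemma with
$$w(a)=(-1)^{\dim A}\,\frac{\vol(T_a(F)\bs T_a(\A)^1)}{\vol(T_a(F_v)/A(F_v))}.$$
The measure on $X_*(A)\otimes\R$ cancels in this quotient. So $w(a)$ depends only on $T_a$ and its local measures. \qed

\medskip
The first identity below is a global form of the Shintani relation.

\begin{prop}\label{identity}
Let $\phi^v$ and $f^v$ match at every $u\neq v$, and have strongly regular support at one finite place.

{\rm (a)} We have $\sum_{\xi\in\Xi}J_\xi(\phi_\xi\phi^v)=\sum_{z\in Z}J_z(f_zf^v)$.

{\rm (b)} The sum of the $J_z(f_zf^v)$ over the $z\in Z$ with $\alpha(z_v)=\beta$ is the same for all $\beta\in\Lambda$.
\end{prop}

\noindent{\bf Proof.} Add up the formulas of Lemma \ref{geom} over $\Xi$, and group the terms by their norm. The classes of norm $a$ are the elements of $X_a(F)$ whose torsor is trivial outside $v$. If $\theta(a)\neq0$, then $X_a(F_v)$ and $Y_a(F_v)$ are non-empty. By Proposition \ref{count} (a), the left side of (a) is therefore
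$$\sum_{a\ {\rm admissible}}w(a)\,\theta(a)\,|B_a|\prod_{u\neq v}SO_a(\phi_u).$$
The same computation with $l=1$ gives the right side, with $f_u$ in place of $\phi_u$. This proves (a). By Proposition \ref{count} (b), each sum in (b) is $|\Lambda|^{-1}$ times the right side of (a). \qed

\subsection{Separating representations}
Let $\Sigma$ be a finite set of places split in $E$, which does not contain $v$ and contains the other Archimedean places. Let $u_0\notin\Sigma\cup\{v\}$ be a finite place where $E$ and $G$ are split. Let $S$ be a finite set containing $\Sigma$, $v$, $u_0$ and the places where $G$ or $E$ is ramified. Put $S_1=S\smallsetminus(\Sigma\cup\{v,u_0\})$.

Let $U=\prod U_u$ be a compact open subgroup outside $\Sigma\cup\{v\}$, which is hyperspecial outside $S$ and equal to $I$ at $u_0$. A representation has {\bf level} $U$ if it has a non-zero vector fixed by $U$.

\begin{prop}\label{lift}
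There is a level $U'=\prod U'_u$ for $G_E$, hyperspecial outside $S$ and Iwahori at $u_0$, with $U'_u$ depending only on $U_u$, such that the following holds. Let $z_0\in Z$, and let $\pi$ be a cuspidal representation of $G_{z_0}$ of level $U$ with $\tr\pi_v(f_{z_0})\neq0$.

{\rm (a)} For some $\xi\in\Xi$ there is a cuspidal $\Pi$ on $G_\xi$, of level $U'$, with $c_\Pi=c_\pi\circ b$ on $\HH_E^S$ and $\Pi_\Sigma\simeq\pi_\Sigma^{\otimes l}$. In situation {\rm (II)}, $\Pi_w\in P$ for all $w|v$.

{\rm (b)} For some $z\in Z$ with $\alpha(z_v)=0$ there is a cuspidal $\pi'$ on $G_z$, of level $U$, with $c_{\pi'}=c_\pi$ on $\HH_F^S$ and $\pi'_\Sigma\simeq\pi_\Sigma$. In situation {\rm (II)}, $\pi'_v\in P$.
\end{prop}

\noindent{\bf Proof.} (a) We choose the test functions as follows.

\begin{itemize}
\item For $u\in S_1$, let $f_u$ be the idempotent of an open subgroup $U_u^1\subset U_u$ small enough for Lemma \ref{near}. Put $\phi_u=j_*f_u$, and choose $U'_u$ so that $\phi_u$ is bi-invariant under it.
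\item At $u_0$, take $f_{u_0}=Q^r$ with $r\geq1$, and $\phi_{u_0}=(Q^r\otimes1_I\otimes\dots\otimes1_I)\s$. Both have strongly regular support by (M3).
\item At $\Sigma$, let $f_\Sigma$ be any sum of $l$-fold convolution products, and let $\phi_\Sigma$ have direct image $f_\Sigma$.
\item Outside $S$, take $T\s$ and $b(T)$, for any $T\in\HH_E^S$.
\end{itemize}

The elements $f_\Sigma\otimes T$ span a $*$-algebra $\mathcal A$. A $\s$-stable cuspidal $\Pi$, unramified outside $S$, has $\Pi_\Sigma\simeq\rho^{\otimes l}$ for some $\rho$. It defines the irreducible $*$-representation $\rho\otimes c_\Pi$ of $\mathcal A$. A cuspidal $\pi'$ of $G_z$, unramified outside $S$, defines the representation $\pi'_\Sigma\otimes(c_{\pi'}\circ b)$. For fixed $r$, both sides of Proposition \ref{identity} (a) are absolutely convergent combinations of traces of such representations. By Lemma \ref{indep} of the Appendix, $\tau=\pi_\Sigma\otimes(c_\pi\circ b)$ has the same coefficient on both sides.

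On the right this coefficient is
$$\sum_{z\in Z}\ \sum_{\pi'}m(\pi')\,\tr\pi'_v(f_z)\prod_{u\in S_1}\dim(\pi'_u)^{U^1_u}\cdot\tr\pi'_{u_0}(Q^r).$$
Here $\pi'$ runs over the cuspidal representations which define $\tau$, and $m(\pi')$ is the multiplicity. The $\pi'$ which contribute have a fixed level, and their Archimedean components lie in a finite set, independently of $r$. So they are finite in number, by Harish-Chandra's finiteness theorem.

By (\ref{positive}) and the invertibility of $Q$, the coefficient has the form $\sum_in_i\lambda_i^r$, with finitely many distinct $\lambda_i\in\C^\times$ and all $n_i>0$. The sum is not empty, because $\pi$ contributes to it. By Vandermonde's determinant it is non-zero for some $r\geq1$.

For that $r$, some $\Pi$ which defines $\tau$ has non-zero twisted trace on $\phi_\xi$, on $\phi_{u_0}$ and on each $\phi_u$, $u\in S_1$. It therefore has level $U'$. In situation (II) its components above $v$ lie in $P$, as $P$ is isolated.

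(b) Apply the same argument with $l=1$ to Proposition \ref{identity} (b), comparing $\beta=\alpha(z_{0,v})$ with $\beta=0$. At $u\in S_1$ we now take the idempotent of $U_u$ itself. \qed

\subsection{Base change for cuspidal representations (Theorem B)}\label{proofB}
Assume first that $E/F$ is cyclic of prime degree. Choose $\Sigma$ as above, then $u_0$ with $\pi_{u_0}$ unramified, and then $S$ and $U$ so that $\pi$ has level $U$. Proposition \ref{lift} (a), in situation (II), gives a cuspidal base change $\Pi_0$ on some $G_{\xi_0}$.

Now apply Proposition \ref{lift} (b) to $\Pi_0$, for the $F$-group ${\rm Res}_{E/F}G$ and the product packet $P^l$ at $v$. For this group the set $Z$ is our set $\Xi$. We obtain a cuspidal base change $\Pi$ on some $G_\xi$, with $\xi\in\Xi$ and $\alpha(\xi_w)=0$ for all $w|v$. It satisfies $\Pi_\Sigma\simeq\pi_\Sigma^{\otimes l}$, and $\Pi_w\in P$ for $w|v$. This gives (a), (b) and (c).

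In general, refine the tower into steps of prime degree. At each step we use one place above $v$, and put the other places above $v$ in $\Sigma$. Twisting identifies the pure inner forms of $G_\xi$ with those of $G$, so $P$ remains an isolated packet. The additivity of $\alpha$ shows that (c) is preserved. The last assertion of the theorem follows from the Hasse principle recalled in section \ref{notglobal}. \qed

\subsection{Base change for completed Hecke algebras (Theorem C)}
Let $G$ be definite, and fix a place $v|p$. Let $z\in Z$. We call an automorphic representation $\pi$ of $G_z$ {\bf selected} if it is trivial at infinity, has a non-zero vector fixed by $U^p$, and satisfies $\tr\pi_v(f_z^n)\neq0$ for some $n$ as in Theorem A. Such a $\pi$ occurs in some $\mathcal C^W\otimes\overline\Q_p$, so $c_\pi$ extends to a continuous character of $\T^S(G_z,U^p)$.

\begin{lemme}\label{dense}
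The characters $c_\pi$, for $\pi$ selected, embed $\T^S(G_z,U^p)$ as a closed subring of $\prod_\pi\overline\Q_p$.
\end{lemme}

\noindent{\bf Proof.} As the ring is compact, it is enough to prove injectivity. Put $\mathcal X=G_z(F)\bs G_z(\A_f)/U^p$. Let $W_n$ be the product of $U_{z,n}$ with torsion-free compact open subgroups at the other places above $p$, chosen so that the $W_n$ shrink to $1$. The stabilizers for the action of $W_n$ on $\mathcal X$ are finite, because $G_z$ is definite. So the action is free. It has finitely many orbits.

Let $\chi_n$ be one of the characters which occur in $f^n_z$, viewed as a character of $W_n$. Let $M_n$ be the $\chi_n^{-1}$-eigenspace of $W_n$ in $\mathcal C\otimes\Z_p[\chi_n]$. The values of $\chi_n$ are roots of unity of $p$-power order, so they are $1$ modulo the maximal ideal of $\Z_p[\chi_n]$. As the action is free, reduction modulo this ideal maps $M_n$ onto the space of all functions $\mathcal X/W_n\to\Fp$.

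Let $t\neq0$ in $\T^S(G_z,U^p)$. As an endomorphism of $\mathcal C$ it can be written $t=p^mt'$, where $t'$ is non-zero modulo $p$ and commutes with $G_z(F\otimes\Q_p)$. The space $\mathcal C/p\mathcal C$ is the union of the spaces of functions $\mathcal X/W_n\to\Fp$. So $t'$, and hence $t$, is non-zero on some $M_n$. Now $M_n\otimes\overline\Q_p$ is a sum of Hecke eigenspaces, and the corresponding representations are selected, by Theorem A (a). Thus $c_\pi(t)\neq0$ for some selected $\pi$. \qed

\medskip
We can now prove Theorem C. Homomorphisms as in the statement restrict to any larger $S$, and they can be composed. So we may assume that $E/F$ is cyclic of prime degree.

Take for $\Sigma$ the set of real places, and choose $u_0\nmid p$ where $U^p$ is hyperspecial. We may shrink $U^p$, so we assume that it is a product and equals $I$ at $u_0$. Let $S$ be as before, containing the places above $p$. We apply Proposition \ref{lift} (a) in situation (I). It gives a level $U'^p$, the same for all selected $\pi$, such that each selected $\pi$ of $G$ has a base change $\Pi$ on some $G_\xi$, $\xi\in\Xi$. This $\Pi$ is trivial at infinity and has a non-zero vector fixed by $U'^p$.

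Let $\T'$ be the closure of the image of $\HH_E^S$ in the finite product $\prod_{\xi\in\Xi}\T^S(G_\xi,U'^p)$. Each $c_\pi\circ b=c_\Pi$ extends to a continuous character of $\T'$. Together these characters give a continuous homomorphism $\T'\to\prod_\pi\overline\Q_p$. It sends a dense subring into $\T^S(G,U^p)$, which is closed by Lemma \ref{dense}. So $b$ induces a continuous homomorphism
$$\T'\longrightarrow\T^S(G,U^p).$$

Next let $\T''$ be defined like $\T'$, but with only those $\xi$ which are trivial at every place. We repeat the argument for the definite $F$-group ${\rm Res}_{E/F}G$, using Lemma \ref{dense} and Proposition \ref{lift} (b). As $v$ is finite, a class in $\Xi$ with $\alpha=0$ is trivial at every place. So for each $\xi\in\Xi$, the identity of $\HH_E^S$ induces a continuous homomorphism $\T''\to\T^S(G_\xi,U'^p)$. It therefore induces one from $\T''$ to $\T'$.

Finally, the finitely many groups $G_\xi$ which define $\T''$ are isomorphic to $G_E$. Under these isomorphisms $U'^p$ becomes finitely many levels of $G_E$. Let $V^p$ be their intersection, and enlarge $S$ so that the isomorphisms respect $\HH_E^S$. Then $\T''$ is a quotient of $\T^S(G_E,V^p)$. The composite
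$$\T^S(G_E,V^p)\longrightarrow\T''\longrightarrow\T'\longrightarrow\T^S(G,U^p)$$
is the required homomorphism. \qed

\section{Appendix: linear independence of traces}

The following is a form of [LL], Lemma 6.1.

\begin{lemme}\label{indep}
Let $\mathcal A$ be a complex $*$-algebra. Let $(\tau_i,V_i)$ be pairwise inequivalent non-zero irreducible $*$-representations of $\mathcal A$ by Hilbert--Schmidt operators, with $\sup_i\|\tau_i(h)\|<\infty$ for each $h\in\mathcal A$. Let $c_i\in\C$. Assume that for all $h,h'\in\mathcal A$,
$$\sum_i|c_i|\,\tr\tau_i(hh^*)<\infty\qquad\text{and}\qquad\sum_ic_i\,\tr\tau_i(hh')=0.$$
Then all the $c_i$ are zero.
\end{lemme}

\noindent{\bf Proof.} Discard the indices with $c_i=0$. Let $H$ be the Hilbert sum of the spaces of Hilbert--Schmidt operators on the $V_i$, with squared norm $\sum_i|c_i|\,\tr(x_ix_i^*)$. The algebra $\mathcal A$ acts boundedly on $H$, on the left and on the right. The summands are irreducible and pairwise inequivalent $*$-bimodules.

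The closure of the image of $\mathcal A$ in $H$ is a sub-bimodule with non-zero projection on each summand. By Schur's lemma it is $H$. The bounded bilinear form $\sum_ic_i\,\tr(x_iy_i)$ vanishes on the image of $\mathcal A$, hence on $H$. So no index remains. \qed

\section{Bibliography}

{\parindent=0pt\parskip=3pt

[AC] J. Arthur, L. Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120 (1989).

[Ar1] J. Arthur, The invariant trace formula I, II, J. Amer. Math. Soc. 1 (1988), 323--383 and 501--554.

[Ar2] J. Arthur, On elliptic tempered characters, Acta Math. 171 (1993), 73--138.

[Ar3] J. Arthur, The $L^2$-Lefschetz numbers of Hecke operators, Invent. Math. 97 (1989), 257--290.

[Ar4] J. Arthur, {\it The endoscopic classification of representations}, AMS Colloquium Publ. 61 (2013).

[BH] A. I. Badulescu, G. Henniart, Shintani relation for base change: unitary and elliptic representations, Contemp. Math. 664 (2016).

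[BP] R. Beuzart-Plessis, A short proof of the existence of supercuspidal representations for all connected reductive $p$-adic groups, Pacific J. Math. 282 (2016), 27--34.

[Cl1] L. Clozel, The fundamental lemma for stable base change, Duke Math. J. 61 (1990), 255--302.

[Cl2] L. Clozel, On the cohomology of Kottwitz's arithmetic varieties, Duke Math. J. 72 (1993), 757--795.

[DM] P. Delorme, P. Mezo, A twisted invariant Paley--Wiener theorem for real reductive groups, Duke Math. J. 144 (2008), 341--380.

[Em] M. Emerton, On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms, Invent. Math. 164 (2006), 1--84.

[EP] M. Emerton, V. Pa\v{s}k\=unas, On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras, J. \'Ec. polytech. Math. 7 (2020).

[FKS] J. Fintzen, T. Kaletha, L. Spice, A twisted Yu construction, Harish-Chandra characters, and endoscopy, Duke Math. J. 172 (2023).

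[FS] J. Fintzen, S. W. Shin, Congruences of algebraic automorphic forms and supercuspidal representations (with appendices by V. Pa\v{s}k\=unas and R. Beuzart-Plessis), Camb. J. Math. 9 (2021).

[Gr] B. Gross, Algebraic modular forms, Israel J. Math. 113 (1999), 61--93.

[Ko1] R. Kottwitz, Sign changes in harmonic analysis on reductive groups, Trans. Amer. Math. Soc. 278 (1983), 289--297.

[Ko2] R. Kottwitz, Stable trace formula: elliptic singular terms, Math. Ann. 275 (1986), 365--399.

[Ko3] R. Kottwitz, Base change for unit elements of Hecke algebras, Compositio Math. 60 (1986), 237--250.

[Ko4] R. Kottwitz, Tamagawa numbers, Ann. of Math. 127 (1988), 629--646.

[KR] R. Kottwitz, J. Rogawski, The distributions in the invariant trace formula are supported on characters, Canad. J. Math. 52 (2000), 804--814.

[La1] J.-P. Labesse, Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable, Duke Math. J. 61 (1990), 519--530.

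[La2] J.-P. Labesse, {\it Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

[LL] J.-P. Labesse, R. P. Langlands, $L$-indistinguishability for $SL(2)$, Canad. J. Math. 31 (1979), 726--785.

[PR] V. Platonov, A. Rapinchuk, {\it Algebraic groups and number theory}, Academic Press (1994).

[Sh] D. Shelstad, Characters and inner forms of a quasi-split group over $\R$, Compositio Math. 39 (1979), 11--45.

[SR] S. Salamanca-Riba, On the unitary dual of real reductive Lie groups and the $A_{\mathfrak q}(\lambda)$ modules: the strongly regular case, Duke Math. J. 96 (1999), 521--546.

[TV] D. Treumann, A. Venkatesh, Functoriality, Smith theory, and the Brauer homomorphism, Ann. of Math. 183 (2016), 177--228.

[Wa1] J.-L. Waldspurger, Le lemme fondamental implique le transfert, Compositio Math. 105 (1997), 153--236.

[Wa2] J.-L. Waldspurger, {\it La formule des traces locale tordue}, Mem. Amer. Math. Soc. 251 (2018).

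[Wl] N. Wallach, On the constant term of a square integrable automorphic form, in {\it Operator algebras and group representations II}, Pitman (1984), 227--237.
\par}

\end{document}
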